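\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theo}{Theorem}[section]
\newtheorem{cor}[theo]{Corollary}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[theo]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbf R}
\newcommand{\Z}{\mathbf Z}
\newcommand{\C}{\mathbf C}
\newcommand{\F}{\mathcal F}
\newcommand{\G}{\mathcal G}
\newcommand{\W}{\mathcal W}
\newcommand{\cS}{\mathcal S}
\newcommand{\cV}{\mathcal V}
\newcommand{\cL}{\mathcal L}
\newcommand{\eps}{\epsilon}
\newcommand{\ot}{\otimes}
\newcommand{\cc}{\stackrel{cc}{\sim}}
\DeclareMathOperator{\col}{col}
\DeclareMathOperator{\row}{row}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
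\newcommand{\id}{\mathrm{id}}

\title{Flows on UHF algebras and their free energies}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\section{Introduction}

A \emph{flow} on a unital $C^*$-algebra $A$ is a point-norm continuous action $\alpha$ of $\R$. For $h\in A_{sa}$ let $\alpha^{(h)}$ be the flow with generator $\delta_\alpha+\ad ih$. Two flows are \emph{cocycle conjugate}, $\alpha\cc\beta$, if $\alpha$ is conjugate to $\Ad u_t\,\beta_t$ for a norm continuous unitary cocycle $u$. Equivalently, $\alpha$ is conjugate to some $\beta^{(h)}$; see \cite{K}. For UHF algebras, the algebras of quantum spin systems, classification up to cocycle conjugacy thus asks when two dynamics are the same up to a bounded change of Hamiltonian.

Infinite tensor products of flows on matrix algebras are called \emph{UHF flows}. Let $D$ be a UHF algebra with $D\ot D\cong D$. Kishimoto \cite{K} found that $D$ carries a \emph{universal} UHF flow $\gamma$, which absorbs all UHF flows on $D$ tensorially and is unique up to cocycle conjugacy. For approximately inner $\alpha$ he characterized the relation $\alpha\ot\gamma\cc\gamma$ by an invariant approximate innerness of the flip. Tensoring with $\gamma$ adds infinitely many non-interacting spins and does not change the KMS states. In this paper we classify \emph{all} flows on UHF algebras after tensoring with $\gamma$. We do not assume approximate innerness, and we allow arbitrary phase transitions.

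The invariant is thermodynamic. If $\omega$ is a KMS functional at inverse temperature $c$, formally $\Tr(e^{-cH}\,\cdot\,)$, let $\omega^h$ be its unnormalized Araki perturbation, formally $\Tr(e^{-c(H+h)}\,\cdot\,)$. A \emph{free energy} of $\alpha$ at $c\in[-\infty,\infty]$ is a function on $A_{sa}$ of the form
\[
F(h)=\begin{cases}
-c^{-1}\log\omega^h(1),&0<|c|<\infty,\\
\tau(h)+s,&c=0,\\
\inf\Spec(H+\pi(h)),&c=+\infty,\\
\sup\Spec(H+\pi(h)),&c=-\infty.
\end{cases}
\]
Here $\omega$ is a nonzero positive $c$-KMS functional, $\tau$ is an invariant tracial state, $s\in\R$, and $(\pi,e^{itH})$ is a nonzero covariant representation with $H$ bounded below, respectively above. Let $\F(\alpha)$ be the space of all pairs $(c,F)$, with the topology of pointwise convergence. One can add constants to free energies. Sums of functionals and direct sums of representations give an operation $\oplus$ on each fibre with $c\neq0$:
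\[
e^{-c(F_1\oplus F_2)}=e^{-cF_1}+e^{-cF_2},
\]
to be read as the minimum at $+\infty$ and the maximum at $-\infty$. A \emph{morphism} $\F(\beta)\to\F(\alpha)$ is a continuous map which preserves $c$, the addition of constants, and $\oplus$.

We will prove in \ref{main} that, for flows $\alpha$, $\beta$ on UHF algebras $A$, $B$ with $A\ot D\cong B\ot D\cong D$,
\[
\alpha\ot\gamma\cc\beta\ot\gamma\quad\Longleftrightarrow\quad\F(\alpha)\cong\F(\beta).
\]
The condition on $A$ and $B$ always holds if $D$ is the universal UHF algebra. Every isomorphism of the invariants lifts, and embeddings are classified as well. It follows (\ref{uhf}) that $\alpha\ot\gamma$ is a UHF flow up to cocycle conjugacy exactly when $\alpha$ has no phase transition at any temperature, zero included. For flows without ground and ceiling states the invariant is just the bundle of KMS simplices (\ref{bundle}).

This bundle goes back to Bratteli, Elliott and Kishimoto \cite{BEK}. Matui and Sato \cite{MS} disproved the Powers--Sakai conjecture that all flows on UHF algebras are approximately inner, and Elliott and Thomsen \cite{ET} determined which bundles occur; see \cite{Th} for zero temperature. Those results construct flows, while ours says when two flows are the same. Kishimoto \cite{K05} recognized cocycle perturbations of AF and UHF flows from nests of almost invariant finite-dimensional subalgebras. The abstract classification theorems of Szab\'o \cite{Sz1} and Gabe--Szab\'o \cite{GS} apply to flows with the Rohlin property \cite{K96}, which excludes KMS states at $c\ne0$ as well as ground states. For flows on the hyperfinite II$_1$ factor see \cite{HM}. A non-equivariant theorem whose invariant also combines finite and infinite parts is announced in \cite{OA}; we do not use it.

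The proof has three steps. At a fixed temperature we find intertwiners in a convex sense, by controlling sums $\sum v_k^*v_k$ and $\sum v_kv_k^*$ (Section 3). This idea comes from Cuntz and Pedersen \cite{CP} and Haagerup \cite{H85}. We then join all temperatures by a finite heat bath, in the spirit of the thermal operations of \cite{B+}, and obtain single operators by the random matrix method of Haagerup and Thorbj{\o}rnsen \cite{HT99} (Section 4). Finally we remove small remainders by means of a periodic loop of flips (Sections 5 and 6). This step plays the part that stable uniqueness and absorption play in \cite{DE,Sch,GS}. The loops are closed as in Kishimoto's cocycle vanishing argument \cite{K96}, and positive polynomials enter as in \cite{HR}. We use neither $KK$-theory nor the classification of nuclear $C^*$-algebras.

\section{Free energies}

We write $\Sp(x)$ for the Arveson spectrum, so that $\Sp(x)=\{\lambda\}$ if $\beta_t(x)=e^{i\lambda t}x\neq0$. If $\Sp(x)\subset[-R,R]$, then $x$ is entire, $\|\beta_z(x)\|\le e^{R|\mathrm{Im}\,z|}\|x\|$ and $\|\delta_\beta(x)\|\le R\|x\|$. When $c\in\R$ is understood we put
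\[
\tilde x=\beta_{-ic/2}(x).
\]
An invariant positive functional is $c$-KMS if and only if $\omega(x^*x)=\omega(\tilde x\tilde x^*)$ for all $x$ of compact spectrum. A covariant representation $(\pi,H)$ is \emph{positive} if $H$ is bounded below. Statements about $c<0$ follow from those about $c>0$ by reversing time, and we often omit them.

We use the following facts from \cite{Ar} and \cite[5.4.1]{BR}. If $h$ has compact spectrum, then $\omega^h=\omega(\Gamma^*\cdot\Gamma)$, where $\Gamma=\Gamma(c,h)$ is the Dyson series for $e^{-c(H+h)/2}e^{cH/2}$. The number $\omega^h(1)$ is weak$^*$ continuous in $\omega$, and continuous for bounded strong convergence of $h$ in the GNS von Neumann algebra. Moreover
\begin{equation}\label{der}
F(h)-F(0)=\int_0^1\omega^{sh}(h)/\omega^{sh}(1)\,ds .
\end{equation}
All free energies are $1$-Lipschitz. Using $\omega\ot\tr$ or $(\pi\ot\id,H\ot1)$, where $\tr$ is the normalized trace, we extend them to self-adjoint matrices.

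The \emph{sequence algebra} of flows on algebras $C_n$ consists of the bounded sequences on which the product flow is norm continuous, modulo the null sequences.

\begin{lem}\label{limit}
Let $F_n$ be a free energy of $C_n$ at $c_n$, with $(F_n(0))$ bounded. Along any free ultrafilter, $F(h)=\lim F_n(h_n)$ is, together with its matrix extensions, a free energy of the sequence algebra $C$ at $c=\lim c_n$.
\end{lem}
\begin{proof}
An element of compact spectrum lifts to a sequence with spectra in any given neighbourhood of that spectrum. So if $c$ is finite, the limit $\omega$ of the normalized functionals is a $c$-KMS state, and for $h$ of compact spectrum the Dyson series converge uniformly in $n$. This settles the case $0<|c|<\infty$. If $c=0$, then $\Gamma(c_n,sh_n)\to1$, and \eqref{der} gives $F(h)=F(0)+\omega(h)$.

Let $c=+\infty$ and $h\in(C\ot M_m)_{sa}$. Let $\rho_n$ be the normalization of $(\omega_n\ot\tr)^{h_n}$ if $c_n<\infty$. Otherwise let it be a vector state whose spectral support for $H_n+\pi_n(h_n)$ is within $1/n$ of $F_n(h_n)$. The limit state is invariant for the flow perturbed by $h$. Its GNS representation is the amplification of a covariant representation $(\pi,H)$ of $C$, and we normalize $H$ so that the cyclic vector $\Omega$ has energy $F(h)$ for $H+\pi(h)$.

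Let $k\in(C\ot M_l)_{sa}$ and $s<F(k)-F(h)$. Let $v$ be an $l\times m$ matrix over $C$ whose spectrum, for the flow perturbed by $k\oplus h$, is a compact subset of $(-\infty,s)$. The KMS condition gives
\[
\rho_n(v_n^*v_n)\le(l/m)\|v_n\|^2e^{c_n(s-F_n(k_n)+F_n(h_n))},
\]
and for $c_n=\infty$ the left side is eventually zero. So $\pi(v)\Omega=0$. It follows that $H+\pi(k)\ge F(k)$ for all $k$. The direct sum of these representations over all $h$ has free energy $F$.
\end{proof}

A positive representation is weakly equivalent to the family of irreducible representations of $C\rtimes\R$ which it weakly contains. These are positive, and its free energy is the infimum of theirs. They are irreducible on $C$ by the Borchers--Arveson theorem \cite[3.2.46]{BR}, which says that in a positive representation the flow is implemented by a positive operator affiliated with $\pi(C)''$.

\begin{lem}\label{order}
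\begin{enumerate}
\item If $0<|c|<\infty$ and $\omega_1,\omega_2$ are $c$-KMS functionals with $\omega_1^h(1)\le\omega_2^h(1)$ for all $h\in C_{sa}$, then $\omega_1\le\omega_2$.
\item Let $(\pi,H)$ and $(\pi',H')$ be positive, with free energies $F\ge F'$ on $C_{sa}$. If $\pi$ is irreducible, then $(\pi,H+\lambda)$ is weakly contained in $(\pi',H')$ for some $\lambda\le0$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) Both functionals have central densities with respect to their sum. By Kaplansky's theorem the inequality holds for central $h$ in the GNS von Neumann algebra of the sum, where it reads $\omega_1(e^{-ch})\le\omega_2(e^{-ch})$.

(2) Take a unit vector $\xi$ in the domain of $H$. Consider the convex set of pairs $(\rho\pi',E)$, where $\rho$ is a normal state and $\rho(H')\le E<\infty$. By the Hahn--Banach theorem and $F\ge F'$, its closure contains $(\omega_\xi\pi,\langle H\xi,\xi\rangle)$. (Since $H'$ is bounded below, a separating functional could be taken with a strictly positive coefficient of $E$.) The energy distributions of an approximating net are tight. So a limit point on $C\rtimes\R$ is a state which restricts to $\omega_\xi\pi$ on $C$ and has mean energy at most $\langle H\xi,\xi\rangle$.

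In its GNS representation the $\pi$-isotypic subspace is invariant under the unitary group and contains the cyclic vector. Hence the representation is $(\pi\ot1,H\ot1+1\ot H_0)$. By purity the cyclic vector is $\xi\ot\zeta$, and $H_0$ has mean at most $0$ in $\zeta$. Take $\lambda\le0$ in $\Spec H_0$.
\end{proof}

Thus a free energy determines its matrix extensions. If $C$ is separable, then by \ref{limit} these depend continuously on it, and $\F(\beta)$ is \emph{compact modulo constants}.

Fix $D$ and a prime $p$ such that $M_p$ embeds unitally in $D$. A \emph{level space} is a finite-dimensional Hilbert space $K$ with a Hamiltonian $H_K$; its partition function is $Z_K(c)=\Tr e^{-cH_K}$. It is \emph{admissible} if $\Spec H_K\subset\Z[1/p]$ and $\cL(K)$ embeds unitally in $D$. We realize $(D,\gamma)$ as the tensor product of all admissible $\cL(K)$, each repeated infinitely often. This is the universal UHF flow, by \cite[3.1, 3.4]{K}. A flow is \emph{stable} if it has the form $(A_0\ot D,\alpha_0\ot\gamma)$, where $A_0$ is UHF or $\C$ and $A_0\ot D\cong D$.

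\begin{prop}\label{restr}
If $\alpha$ is a flow on a UHF algebra or on $\C$, then restriction is an isomorphism $\F(\alpha\ot\gamma)\to\F(\alpha)$.
\end{prop}
\begin{proof}
Surjectivity follows by tensoring with the product Gibbs state, or a product ground or ceiling representation, of $\gamma$. Let $\cL(K)$ be a finite product of factors of $D$, let $h\in(A\ot\cL(K))_{sa}$, and let $F_0$ be the restriction of $F$. Then $F(h)-F(0)=F_0(H_K+h)-F_0(H_K)$, which gives injectivity. The inverse is continuous by compactness.
\end{proof}

\begin{lem}\label{stable}
\begin{enumerate}
\item Let $C$ be separable and $0<|c|<\infty$. A factorial $c$-KMS state of $C\ot D$ generates a factor of type III$_1$. If $C$ is nuclear, this is the Araki--Woods factor $R_\infty$.
\item Two positive representations of a stable flow $(A,\alpha)$ with the same free energy have the same kernel in $A\rtimes\R$.
\end{enumerate}
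\end{lem}
\begin{proof}
(1) The state is a product whose second factor generates $R_\infty$. The last assertion is the uniqueness of the injective factor of type III$_1$ \cite{Co,H87}.

(2) By \ref{order}(2) it suffices to show that a positive $(\pi,H)$ weakly contains $(\pi,H+\lambda)$ for $0<\lambda\in\Z[1/p]$. Let $s_j$ be the matrix unit $e_{21}$ in the $j$th factor $M_p$ of $D$ with Hamiltonian $\mathrm{diag}(0,\lambda,\dots,\lambda)$. Then $\lambda\sum_{j\le n}\pi(1-s_j^*s_j)\le H-\inf\Spec H$ for all $n$. So $\pi(s_j^*s_j)\to1$, and $\pi(s_j^*a)e^{itH}\pi(s_j)\to\pi(a)e^{it(H+\lambda)}$ weakly.
\end{proof}

From now until Section 7, $(B,\beta)$ is a stable flow. A \emph{module} is a finitely generated projective Hilbert $B$-module $X$ with a strongly continuous one-parameter group of isometries compatible with $\beta$. The algebra $\cL(X)$ of adjointable operators is UHF. All induced flows, including those on $\cL(X,Y)$, are denoted by $\beta$, and we put
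\[
\|v\|_\beta=\sup_{|t|\le1}\|\beta_t(v)-v\| .
\]
We write $(X,h)$ for the perturbation of $X$ by $h\in\cL(X)_{sa}$, and $\dim X$ for the trace of its $K_0$-class. Modules of equal dimension are isomorphic as Hilbert modules.

Every nonzero module has a multiple isomorphic to some $(B^m,h)$, and we set $F(X)=F(h)$ for $F\in\F(\beta)$. This is well defined; for $c=0$ one uses that $\tr(u^*\delta(u))=0$ for smooth unitaries in a UHF algebra. By the usual Morita correspondence, the functions $h\mapsto F(X,h)$ are exactly the free energies of $\cL(X)$. For finite $c$ put
\[
Z_F(X)=\dim X\cdot e^{-cF(X)}.
\]
This is the mass of the KMS functional induced on $\cL(X)$. It is additive, and $Z_F(X\ot K)=Z_F(X)Z_K(c)$. At $c=+\infty$ we have $F(X\oplus Y)=\min(F(X),F(Y))$.

The constants in $O(\eps)$ will depend only on $p$. By smoothing, a unitary or projection $v$ with $\|v\|_\beta\le\eps$, for small $\eps$, is within $O(\eps)$ of one whose derivative is $O(\eps)$. So such a unitary changes free energies by $O(\eps)$, and the range of such a projection is a module after a perturbation of size $O(\eps)$.

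\begin{rem}\label{fresh}
After arbitrarily small perturbations, finitely many modules and operators involve only finitely many of the factors of $D$ in $B=B_0\ot D$. Any admissible $\cL(K)$ then occurs as an unused factor. It acts equivariantly on the modules and commutes with the operators. This has two consequences, both valid up to arbitrarily small errors.

(a) An element of $\cL(X,Y)\ot D$ can be replaced by an element of $\cL(X,Y)$ satisfying the same finitely many norm estimates.

(b) Cutting by an invariant minimal projection of the unused factor and shifting the energy, we can write $X\cong X'\ot K$, with the given operators acting on $X'$. We call this \emph{division} by $K$.
\end{rem}

\section{Intertwiners at a fixed temperature}

A \emph{column} is a finite family $v=(v_k)$ of elements of compact spectrum. Linear maps act on columns entrywise, and
\[
\col v=\sum v_k^*v_k,\qquad\row v=\sum v_kv_k^*.
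\]
Concatenating $\sqrt s\,v$ and $\sqrt{1-s}\,v'$ produces convex combinations of all such quantities simultaneously.

\begin{lem}\label{kms}
Let $e,f$ be invariant projections for a flow $(C,\beta)$, with $e\le\col v$ for some column in $fCe$. Let $c\in\R$, and let $\mu\ne0$ and $\nu$ be positive functionals on $eCe$ and $fCf$ such that
\begin{equation}\label{ineq}
\mu(v^*v)\le\nu(\tilde v\tilde v^*)
\end{equation}
for all $v\in fCe$ of compact spectrum. Then \eqref{ineq} also holds with $\mu$ replaced by a $c$-KMS functional $\omega$ (a trace if $c=0$) such that $\omega(e)\ge\mu(e)$.
\end{lem}
\begin{proof}
The positive functionals satisfying \eqref{ineq} form a compact set. Let $\omega$ maximize the mass on it. The set is stable under $\mu\mapsto\sum\mu(y_k^*\cdot y_k)$ whenever $y$ is a column in $eCe$ with $\row\tilde y\le e$. Hence $\omega(\col y)\le\|\row\tilde y\|\,\omega(e)$ for every $y$.

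Let $a$ and $h=h^*$ in $eCe$ have compact spectrum. Define $x$ by $\tilde x=ih-\tilde a\tilde a^*/2$, and take $y=(e+sx,\sqrt s\,a)$. Then $\row\tilde y=e+s^2\tilde x\tilde x^*$. Letting $s\downarrow0$ gives
\[
\omega(x+x^*+a^*a)\le0 .
\]
With $a=0$ and both signs of $h$ we get $\omega\beta_{ic/2}(h)=\omega\beta_{-ic/2}(h)$. If $c\ne0$, the entire function $\omega\beta_z(h)$ is therefore periodic and bounded, so $\omega$ is invariant. With $h=0$ we now get $\omega(a^*a)\le\omega(\tilde a\tilde a^*)$. Replacing $a$ by $\tilde a^*$ gives the reverse inequality.
\end{proof}

\begin{lem}\label{local}
Let $X,Y$ be nonzero modules and $\kappa>0$.
\begin{enumerate}
\item If $c$ is finite, $r>0$, and $Z_F(X)\le rZ_F(Y)$ for all $F$ at $c$, there is a column $v$ in $\cL(X,Y)$ with $\|\col v-1\|<\kappa$ and $\|\row\tilde v\|<r+\kappa$.
\item If $F(X)\ge F(Y)+s$ for all $F$ at $+\infty$, there is a column with $\|\col v-1\|<\kappa$ and $\Sp v\subset(-\infty,\kappa-s)$.
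\end{enumerate}
\end{lem}
\begin{proof}
(1) Suppose that $(1,r)$ is outside the closure of the convex cone of pairs $(\col v-a,\row\tilde v+b)$ with $a,b\ge0$. Separation gives positive $\mu,\nu$ satisfying \eqref{ineq} and $\mu(1)>r\nu(1)$. Take $\omega$ from \ref{kms} and extend it to a KMS functional on $\cL(X\oplus Y)$. Then $\omega(\tilde v\tilde v^*)\le\nu(\tilde v\tilde v^*)$, so $\omega(1_Y)\le\nu(1)$, contrary to the hypothesis.

So there are columns with $\col v\ge1-\kappa'$ and $\row\tilde v\le r+\kappa'$, for any $\kappa'>0$. Averaging time translates of such a column, we make $\col v$ as nearly invariant as we like, with its norm and spectrum in fixed bounded sets. A polynomial $b$ in $\col v$ approximating $(\col v)^{-1/2}$ then satisfies $\tilde b\approx b$. Take $vb$.

(2) Suppose an invariant state of $\cL(X)$ kills $v^*v$ whenever $\Sp v\subset(-\infty,\kappa/2-s)$. Its GNS representation gives a covariant representation in which the Hamiltonian of $X$ has the eigenvalue $0$ and that of $Y$ is at least $\kappa/2-s$. This representation is positive and contradicts the hypothesis. By compactness there is thus a column with spectrum in $(-\infty,\kappa/2-s)$ such that $\col v$ is strictly positive on all invariant states. After averaging, $\col v$ is bounded below by a fixed positive constant and is as nearly invariant as we like. Multiply by an approximation of $(\col v)^{-1/2}$ with spectrum in $(-\kappa/2,\kappa/2)$.
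\end{proof}

\begin{lem}\label{compress}
Let $M=\pi(C)''$ for a covariant representation of a flow $(C,\beta)$.
\begin{enumerate}
\item If $0<|c|<\infty$ and $M$ has no normal $c$-KMS state, there is a net of columns $y$ in $M$ with $\col y\le1$ such that $\col y\to1$ and $\row\tilde y\to0$ $\sigma$-weakly.
\item If $M$ has no normal positive representation, then for every $R$ there is a net of columns with $\col y\le1$, $\col y\to1$ and $\Sp y\subset(-\infty,-R]$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) Fix $\kappa>0$ and a normal state $\nu_0=\langle\,\cdot\,\Omega,\Omega\rangle$. Let $k(t)=\lambda/(\pi\cosh\lambda t)$ with $\lambda=1/|c|$. Then $\int k=1$ and $\mathrm{Re}\,k(z)>0$ for $|\mathrm{Im}\,z|\le|c|$. Put $\beta_k=\int k(t)\beta_t\,dt$ and $\nu=\nu_0\beta_k$. Consider the convex set of elements $d=\beta_k(\col v)$, where $v$ is a column in $C$ with $\nu(\row\tilde v)\le\kappa$. We claim that the infimum over this set of
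\[
\nu_0((1+d)^{-1})=\max_{\|\xi\|\le1}\big(2\,\mathrm{Re}\langle\xi,\Omega\rangle-\langle(1+d)\xi,\xi\rangle\big)
\]
is zero. Otherwise Ky Fan's minimax theorem gives $\xi\ne0$ with $\langle d\xi,\xi\rangle\le1$ for all $d$. Then $\mu=\kappa\,\omega_\xi\beta_k$ satisfies \eqref{ineq}. By \ref{kms} there is a nonzero KMS functional dominated by $\nu$, hence normal. This is a contradiction.

Choose $d$ with $\nu_0((1+d)^{-1})<\kappa$ and let $b=(1+d)^{-1/2}$. Since $\beta_z(d)$ has positive real part in the above strip, the formula $b=\pi^{-1}\int_0^\infty s^{-1/2}(s+1+d)^{-1}ds$ shows that $b$ is analytic there and that $\|\tilde b\|\le1$. The continuous family $y(t)=k(t)^{1/2}\beta_t(v)b$ satisfies $\col y=d(1+d)^{-1}$ and $\nu_0(\row\tilde y)\le\kappa$. Riemann sums and Fej\'er smoothing of $b$ turn it into a column. Since $\nu_0$ and $\kappa$ were arbitrary, (1) follows.

(2) Realize $M\rtimes\R$ in $M\bar\ot B(L^2(\R))$, with the flow implemented by $1\ot e^{itP}$. The spectral projection $e$ of $P$ for $(-\infty,-R]$ has central support $1$ in $M\rtimes\R$, because the complement of its central support carries a positive representation. Choose partial isometries $w_k=ew_k$ in $M\rtimes\R$ with $\sum w_k^*w_k=1$. Take a unit vector $\zeta$ with spectral support in $[0,1]$ and an orthonormal basis $(\xi_j)$ of $eL^2(\R)$ with bounded spectral supports. The crossed product is fixed by $\beta_t\ot\Ad e^{-itP}$. So the slices $y_{kj}=(\id\ot\langle\,\cdot\,\zeta,\xi_j\rangle)(w_k)$ have compact spectrum in $(-\infty,-R]$, and $\sum y_{kj}^*y_{kj}=1$.
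\end{proof}

Let $e,f$ be invariant projections in $(C,\beta)$. Suppose given a positive contraction $d\in eCe$, a number $0<r\le2$, and finitely many maps $\Delta_j(v)=a_jv-va_j'$ on $fCe$, where $a_j\in fCf$ and $a_j'\in eCe$ are contractions. A column $v$ in $fCe$ is \emph{$(T,\kappa)$-good at $c$} if, for all $j$ and $|t|\le T$,
\[
\|\col\beta_t(v)-d\|<\kappa,\qquad\|\col\Delta_j\beta_t(v)\|<\kappa,
\]
and in addition
\[
\begin{cases}
\|\row\tilde v\|\le r\ \text{ and }\ \|\row\Delta_j\beta_t(\tilde v)\|<\kappa&\text{if $c$ is finite},\\
\pm\Sp v\subset(-\infty,\kappa)&\text{if }c=\pm\infty.
\end{cases}
\]

\begin{prop}\label{inter}
Let $(A,\alpha)$ be stable, and let $\varphi,\psi$ be unital equivariant homomorphisms of $A$ into a separable flow $C_0$. Suppose that $F\varphi=F\psi$ for every free energy $F$ of $C_0$ at every $c\neq0$. Put $C=C_0\ot D$ and $\Delta_a(v)=\psi(a)v-v\varphi(a)$. Then for all $c$, $T$ and $0<\kappa<1$ there is a column in $C$ which is $(T,\kappa)$-good at $c$ for $d=1$, $r=1+\kappa$ and any given finitely many $\Delta_a$ with $\|a\|\le1$.
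\end{prop}
\begin{proof}
Since $\Delta_a\beta_t=\beta_t\Delta_{\alpha_{-t}(a)}$, we may enlarge the finite set and take $T=0$. For $c=0$, take a large matrix subalgebra $M_m\subset A$ and a copy of $M_m$ in $D$. The product of the flips of this copy with $\psi(M_m)$ and with $\varphi(M_m)$ intertwines $\varphi$ and $\psi$ on $M_m$. It suffices to smooth this unitary.

Let $0<c\le\infty$ and suppose the assertion fails. By separation there are hermitian functionals $f_0,f_a,f_a'$ and $f_1\ge0$ such that
\[
\Xi(v)=f_0(\col v-1)+\sum_af_a(\col\Delta_av)+f_1(\row\tilde v-1)+\sum_af_a'(\row\Delta_a\tilde v)\ge1
\]
for all columns. If $c=\infty$, the last two terms are absent and we require $\Sp v\subset(-\infty,\kappa)$.

Take a separable representation $\pi_0$ in which these functionals are normal. Let $M\subset L^\infty(\R,\pi_0(C)'')$ be the von Neumann algebra generated by the functions $t\mapsto\pi_0\beta_t(x)$, $x\in C$. By Kaplansky's theorem and smoothing, $\int_0^1\Xi(v(t))\,dt\ge1$ for all columns in $M$, with the same spectral restriction if $c=\infty$. We will find an invariant central projection $z$ and nets of columns $v'$ in $Mz$ and $v''$ in $M(1-z)$ with the following properties, the limits being $\sigma$-weak and $a\in A$ arbitrary.
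\begin{itemize}
\item For $v=(v',v'')$, $\col v$ is bounded, $\col v\to1$ and $\col\Delta_av\to0$.
\item If $c<\infty$, then $\row\tilde v'$ is bounded, $\row\tilde v'\to z$, $\row\Delta_a\tilde v'\to0$ and $\row\tilde v''\to0$.
\end{itemize}
This gives a contradiction. Indeed, on a short interval around $t_0$ the map $\Delta_a$ occurring in $\Xi$ is uniformly close to the map $\Delta_{\alpha_{-t_0}(a)}$ of $M$. The row terms for $v''$ are controlled by $\row(xw-wx')\le2x(\row w)x^*+2\|x'\|^2\row w$. So the upper limit of the integrals is at most $0$.

If $c<\infty$, let $z$ be the support of the normal $c$-KMS states. If $c=\infty$, let $z$ be the largest central projection on which the flow is implemented by a positive affiliated operator $H$. Then \ref{compress} applies to $M(1-z)$. With $y$ from that lemma and matrix units $(e_{lk})$ of a large matrix subalgebra of $A$, put
\begin{equation}\label{spread}
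v''=\Big(\sum_l\psi(e_{lk})\,y\,\varphi(e_{1l})\Big)_k .
\end{equation}
This column intertwines $\varphi$ and $\psi$ on the subalgebra, and $\col v''=\sum_l\varphi(e_{l1})(\col y)\varphi(e_{1l})$. Replace the matrix units by close elements of compact spectrum, and choose $y$ afterwards. This gives the required $v''$.

\emph{The column $v'$ for $c<\infty$.} First let $\omega$ be a factorial $c$-KMS state of $C$, generating the III$_1$ factor $N$. By \ref{order}, $\omega\varphi=\omega\psi=:\rho$. So $\varphi$ and $\psi$ extend to normal embeddings of $R=\pi_\rho(A)''$. By Takesaki's theorem both images admit $\omega$-preserving expectations, which we view as maps $E_\varphi,E_\psi:N\to R$. By \ref{stable} and central decomposition, $R\cong Z(R)\bar\ot R_\infty$. Hence there are increasing finite-dimensional subalgebras $R_k$ with dense union, and normal expectations $E_k$ onto them, such that $\|\rho E_k-\rho\|\to0$.

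The expectation $E_kE_\varphi$ is determined by normal states on the corners $\varphi(e)N\varphi(e)$, with one minimal projection $e$ from each simple summand of $R_k$. The same holds for $\psi$. By the Connes--St{\o}rmer theorem \cite{CS}, any two normal states of a III$_1$ factor are approximately unitarily equivalent in norm. So corresponding states are approximately conjugate by partial isometries from $\varphi(e)$ to $\psi(e)$. Spreading these over the matrix units, we obtain unitaries $u_k$ with $\Ad u_k\,\varphi=\psi$ on $R_k$ and $\|[u_k,\omega]\|\to0$. It follows that $\Delta_au_k\to0$ $*$-strongly for all $a$.

Now let $\omega$ be a faithful normal KMS state of $Mz$. In the fibres of its central decomposition we may choose the above unitaries, up to any given error, from a fixed countable dense set of unitaries of $C$, and hence measurably. This gives unitaries $u_k\in Mz$ with $\|[u_k,\omega]\|\to0$ and $\Delta_au_k\to0$ $*$-strongly. Since $\beta$ is a rescaled modular group, the Powers--St{\o}rmer inequality gives $\beta_t(u_k)-u_k\to0$ $*$-strongly. Let $v'=\int g(t)\beta_t(u_k)\,dt$, where $\int g=1$ and $\hat g\in C_c^\infty$. Both $v'-u_k$ and $\tilde v'-u_k$ are bounded and tend to zero $*$-strongly, as required.

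\emph{The column $v'$ for $c=\infty$.} Let $\mathcal C\subset Mz$ be the image of $C\rtimes\R$ defined by $H$, and let $\hat\varphi,\hat\psi:A\rtimes\R\to\mathcal C$ be the induced homomorphisms. Every irreducible representation of $\mathcal C$ is positive. So by the hypothesis and \ref{stable}(2), $\hat\varphi(x)$ and $\hat\psi(x)$ generate the same ideal for every $x$. For homomorphisms from a nuclear algebra this implies that $\hat\varphi$ is a point-norm limit of maps $\sum w_k^*\hat\psi(\cdot)w_k$. This is a theorem of Kirchberg and R{\o}rdam; see \cite[Theorem 3.3]{Ga}.

Put $v=(g(H)w_k)_k$, where $0\le g\le1$ has compact support and increases to $1$. We obtain a sequence of columns, with $\col v$ bounded, such that $\sum v_k^*\psi(a)e^{itH}v_k\to\varphi(a)e^{itH}$ for all $a$ and $t$. Expanding squares gives $\col v\to z$, $\col\Delta_av\to0$ and $\col(\beta_t(v)-v)\to0$. Let $v'$ be the smoothing of $v$ by a probability density whose Fourier transform is supported in $(-\kappa,\kappa)$.
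\end{proof}

\section{A heat bath}

\begin{lem}\label{bath}
For $0<\eps<1$ there are $T$ and $\kappa$, depending only on $\eps$, with the following property. Suppose $(T,\kappa)$-good columns for the data $(d,r,\Delta_j)$ exist at every $c\in[-\infty,\infty]$. Then there are an admissible $K$ and a column $w$ in $fCe\ot\cL(K)$ with $\Sp w\subset[-\eps,\eps]$ and
\[
\|\col w-d\|<\eps,\quad\|\row w\|<r+\eps,\quad\|\col\Delta_jw\|<\eps,\quad\|\row\Delta_jw\|<\eps .
\]
\end{lem}
\begin{proof}
Fix a real $u\in C_c^\infty(\eps/2,\eps)$ with $\|u\|_2=1$. Let $v$ be good at $c\ge0$; for $c<0$ reflect $u$. Let $v_s$ be obtained from $v$ by the Fourier multiplier $\lambda\mapsto u(\lambda-s)$. It is norm continuous and compactly supported in $s$, and $\Sp v_s\subset s+[-\eps,\eps]$. If $c$ is finite, $e^{cs/2}v_s$ is obtained in the same way from $\tilde v$, using $u_c(\lambda)=e^{-c\lambda/2}u(\lambda)$. For $\Delta=\id$ or $\Delta_j$, Plancherel's theorem gives
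\begin{align*}
\int\col\Delta v_s\,ds&=\int|\hat u(t)|^2\col\Delta\beta_t(v)\,dt,\\
\int e^{cs}\row\Delta v_s\,ds&=\int|\hat u_c(t)|^2\row\Delta\beta_t(\tilde v)\,dt .
\end{align*}
For all $c\ge0$ we have $\|u_c\|_2\le1$ and $\|u_c'\|_2\le\|u'\|_2+2/\eps$. So one $T$ makes the mass of every $|\hat u_c|^2$ outside $[-T,T]$ less than $\eps/100$. Take $\kappa=\eps/100$. The integrals then satisfy the four required estimates with $\eps/2$ in place of $\eps$.

The row estimates persist with the weight $e^{c's}$ for all $c'$ near $c$. This is also true near $c=+\infty$: there $v_s=0$ unless $s\le-\eps/4$, so the weighted row integrals tend to zero as $c'\to\infty$.

Pass to a finite cover and to Riemann sums with a common mesh $\lambda\in\Z[1/p]$. We obtain a continuous partition of unity $(\chi_i)$ on $[-\infty,\infty]$ and finitely many columns $v^i_m$, $m\in\Z$, with $\Sp v^i_m\subset m\lambda+[-\eps,\eps]$. For every $c\in\R$ the sums
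\begin{equation}\label{sums}
\sum_{i,m}\chi_i(c)\col\Delta v^i_m,\qquad\sum_{i,m}\chi_i(c)e^{cm\lambda}\row\Delta v^i_m
\end{equation}
satisfy the estimates with $3\eps/4$. Near $+\infty$ only terms with $m<0$ occur, and near $-\infty$ only terms with $m>0$. So all coefficient functions in \eqref{sums} are bounded and uniformly continuous.

For large $N$ put $c_k=-k/\sqrt N$. Let $K$ have the eigenvalues $k\lambda$, $|k|\le N$, with multiplicities $n_k$ proportional to $\exp(-\lambda k^2/2\sqrt N)$. By taking the factor of proportionality large and rounding, we make $\sum n_k$ a power of $p$, with negligible relative errors. For fixed $m$,
\[
n_{k+m}/n_k=(1+o(1))\,e^{c_{k+m}m\lambda}\qquad(N\to\infty),
\]
uniformly in $k$. Let $w$ consist of all
\[
\chi_i(c_k)^{1/2}\,n_{k-m}^{-1/2}\;v^i_m\ot x,
\]
where $x$ runs over the matrix units from level $k$ to level $k-m$. By the sign condition, level $k-m$ exists whenever $\chi_i(c_k)\ne0$ and $v_m^i\neq0$. Clearly $\Sp w\subset[-\eps,\eps]$. Both $\col\Delta w$ and $\row\Delta w$ are diagonal over the levels. On level $k$ the first is the first sum in \eqref{sums} at $c_k$. The second is
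\[
\sum_{i,m}\chi_i(c_{k+m})\frac{n_{k+m}}{n_k}\row\Delta v^i_m,
\]
with nonexistent levels omitted. This is at most the second sum in \eqref{sums} at $c_k$, plus $o(1)$.
\end{proof}

\begin{lem}\label{free}
Let $w$ be a column in $\cL(X,Y)\ot D$ with $\Sp w\subset[-\eps,\eps]$. Put $a=\|\col w\|^{1/2}$ and $b=\|\row w\|^{1/2}$. There is $S\in\cL(X,Y)$ satisfying, up to arbitrarily small errors,
\begin{gather*}
\|S\|\le a+b,\qquad\|S\|_\beta\le\eps(a+b),\qquad\|S^*S-d\|\le\|\col w-d\|+2ab+b^2,\\
\|\Delta_jS\|\le\|\col\Delta_jw\|^{1/2}+\|\row\Delta_jw\|^{1/2},
\end{gather*}
and also $S^*S\ge(s-b)^2$ if $\col w\ge s^2$ with $s>b$.
\end{lem}
\begin{proof}
Let $\ell_k,\ell_k'$ be the creation operators of orthonormal vectors on a full Fock space, with the trivial flow. Put $S_1=\sum w_k\ot\ell_k$ and $S_2=\sum w_k\ot\ell_k'^*$. Then $S_1^*S_1=\col w$ and $S_2S_2^*=\row w$, and likewise after applying $\Delta_j$. So $S_1+S_2$ satisfies all the estimates. By the strong convergence of Gaussian random matrices \cite{HT05}, the $C^*$-algebra of the circular system $(\ell_k+\ell_k'^*)$ embeds unitally in $\prod M_{p^n}/\bigoplus M_{p^n}$. As $\cL(X\oplus Y)\ot D$ is nuclear, we may replace the circular system by matrices. Now use \ref{fresh}(a).
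\end{proof}

\begin{prop}\label{compare}
Let $r<1$. Suppose that $Z_F(X)\le rZ_F(Y)$ for all $F$ at finite $c$, and that $\pm F(X)\ge\pm F(Y)$ for all $F$ at $\pm\infty$. Then there are isometries $V\in\cL(X,Y)$ with $\|V\|_\beta$ arbitrarily small.
\end{prop}
\begin{proof}
Apply \ref{local}, \ref{bath} and \ref{free} with $d=1$. For small $\eps$ the lower bound for $S^*S$ is independent of $\eps$. Take $V=S|S|^{-1}$.
\end{proof}

\section{Uniqueness}

Let $(A,\alpha)$ be a stable flow or $\C$. An \emph{asymptotic morphism} $x=(X_n,\varphi_n)$ is a sequence of modules and unital completely positive maps $\varphi_n:A\to\cL(X_n)$ which are asymptotically multiplicative and asymptotically equivariant. The latter means that $\sup_{|t|\le1}\|\beta_t\varphi_n(a)-\varphi_n\alpha_t(a)\|\to0$ for each $a$. For $y=(Y_n,\psi_n)$ and a finite set $\G$ of contractions of $A$, put
\[
d_\G(x,y)=\limsup_n\,\inf_u\,\max\{\|u\|_\beta,\ \|u\varphi_n(a)-\psi_n(a)u\|:a\in\G\},
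\]
where $u$ runs over the unitaries in $\cL(X_n,Y_n)$. Identifying $x$ and $y$ when all $d_\G$ vanish, we get a semigroup $\cV(A)$ under direct sum. For $d=d_\G$ we have $d(x+x',y+y')\le\max(d(x,y),d(x',y'))$. We write $x\le y$ if $y=x+x'$ for some $x'$. This holds whenever there are isometries $X_n\to Y_n$ which are asymptotically invariant and asymptotically intertwining. A single module defines a constant sequence in $\cV(\C)$.

Consider the ring of functions $f/Z_K$ on $\R$, where $f$ is an integer combination of exponentials $e^{-\lambda c}$ with $\lambda\in\Z[1/p]$, and $K$ is admissible of $p$-power dimension. Let $\cS$ be the set of its strictly positive elements. By P\'olya's theorem, a polynomial in $t$ which is positive on $(0,\infty)$ has nonnegative coefficients after multiplication by a high power of $1+(p-1)t$. So every element of $\cS$ has the form $Z_{K'}/Z_K$.

By \ref{fresh}(b), tensoring with an admissible $K$ is a bijection of $\cV(A)$. It is isometric for each $d_\G$, because a unitary $X\ot K\to Y\ot K$ can be divided along with the modules. Hence the semiring $\cS$ acts on $\cV(A)$ by additive contractions. We will use the coordinate
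\[
\sigma(c)=(1+(p-1)e^{-c})^{-1}\in\cS,
\]
which identifies $[-\infty,\infty]$ with $[0,1]$.

\begin{lem}\label{cancel}
Let $d=d_\G$ and $0<\eps\in\Z[1/p]$. Suppose that the following conditions hold, and also hold with $x$ and $y$ interchanged.
\begin{enumerate}
\item $wx\le y$ for all $w\in\cS$ with $\sup_cw(c)e^{\eps|c|}<1$.
\item $d(x+qy,y+qy)\le\eps'$ for some $q\in\cS$ with $q(0)\le1$.
\end{enumerate}
Then $d(x,y)=O(\eps+\eps')$.
\end{lem}
\begin{proof}
We first show that, for $u,u'\in\cS$, $\lambda>0$ and any $x'\in\cV(A)$,
\begin{equation}\label{shift}
|\log(u'/u)|\le\lambda|c|\ \text{ on }\R\quad\Longrightarrow\quad d(ux',u'x')\le2p\lambda .
\end{equation}
Choose $\lambda_1,\lambda_2>\lambda$ in $\Z[1/p]$ whose sum is an integral power of $p$ and at most $2p\lambda$. Solve $u=u_1+u_2$ and $u'=e^{\lambda_1c}u_1+e^{-\lambda_2c}u_2$. The solutions are strictly positive. They lie in our ring: in a suitable variable $t=e^{-c/p^m}$ their numerators vanish at $t=1$, and the new denominator is a monomial times $(1-t)(1+t+\dots+t^{p^j-1})$. Multiplication by $e^{\pm\lambda_ic}$ merely shifts the energy by $\lambda_i$. This proves \eqref{shift}.

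Let $\chi$ be a power of $p^2/(e^c+e^{-c}+p^2-2)$ so high that $\chi q\le2$. Then $\chi\le1=\chi(0)$. Choose $0<\kappa<1/2$ with $\kappa(1-\chi)\le\eps|c|$. There is $w\in\cS$ with
\[
1-\kappa\le we^{\eps|c|}\le1-\kappa/2 .
\]
Indeed, $e^{-\eps|c|}(e^{\eps c}+(p-1)e^{-\eps c})$ is continuous and positive on $[-\infty,\infty]$, and the polynomials in $\sigma$ over $\Z[1/p]$ are dense in the continuous functions.

Write $x=wy+x_0$ and $y=wx+y_0$. Substituting repeatedly gives $y=gx_0+y_1$ with $g=w(1+w^2+\dots+w^{2n})$. For large $n$,
\[
1/g\le2(w^{-1}-w)\le4\sinh\eps|c|+6\kappa e^{\eps|c|}.
\]
Now
\begin{align*}
x+3y&=(1+g)x_0+(2+w)y+y_1,\\
\chi x+(4-\chi)y&=(\chi+g)x_0+(3-\chi+\chi w)y+y_1,
\end{align*}
and
\begin{align*}
1\le\frac{1+g}{\chi+g}&\le1+10\eps|c|e^{\eps|c|}\le e^{11\eps|c|},\\
1\le\frac{3-\chi+\chi w}{2+w}&\le1+(1-\chi)(1-w)\le e^{2\eps|c|}.
\end{align*}
By \eqref{shift} the two elements are at distance $O(\eps)$. Multiplying (2) by $\chi$ and adding $(4-\chi-\chi q)y$, we see that the second is within $\eps'$ of $4y$. So $d(x+3y,4y)=O(\eps+\eps')$, and by symmetry the same holds for $d(y+3x,4x)$.

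We can therefore pass from $p^3x$ to $p^3y$ by changing one summand at a time, since at least three of the other summands are always of the same kind. Finally divide by $p^3$.
\end{proof}

For $0<\eta\in\Z[1/p]$ put $L=2\pi/\eta$ and $\ell^2=L^2(\R/L\Z)$, with the translation group. It has a basis $(\xi_n)_{n\in\Z}$ of characters with energies $n\eta$. We write $\ell^2(I)$ for the span of the $\xi_n$ with $n\in I$. An $L$-periodic loop $U$ of operators acts on $X\ot\ell^2$, and then $\beta_s(U)(t)=\beta_s(U(t-s))$.

Define a unitary $J:\C\oplus\ell^2\to\ell^2$ by $J1=\xi_0$, $J\xi_n=\xi_{n+1}$ for $n\ge0$, and $J\xi_n=\xi_n$ for $n<0$. Then $\|J\|_\beta\le\eta$. If $U$ is a trigonometric polynomial, then $J^*UJ-(0\oplus U)$ is a finite matrix whose entries are linear combinations of the coefficients of $U$.

\begin{lem}\label{loop}
Let $\eta\le\eps$, and let $U$ be a continuous loop of unitaries in $\cL(X,Y)$ with $\|U\|_\beta\le\eps$. There are an $N$, depending only on $\eps$, $\eta$ and the modulus of continuity of $U$, and a unitary
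\[
W:X\oplus(Y\ot\ell^2[-N,N])\to Y\oplus(Y\ot\ell^2[-N,N])
\]
with $\|W\|_\beta=O(\eps)$. If $a,b$ are contractions with $\sup_t\|U(t)a-bU(t)\|\le\eps$, then $\|W(a\oplus b)-(b\oplus b)W\|=O(\eps)$.
\end{lem}
\begin{proof}
With all of $\ell^2$ in place of $\ell^2[-N,N]$, the unitary $J^*UJ(1\oplus U^*)$ has these properties. Approximating $U$ by a Fej\'er mean, we see that it differs from $0\oplus1$ by a finite matrix of controlled size, up to an error as small as we please. Compress it and take the polar part.
\end{proof}

\begin{prop}\label{modules}
If $\dim X=\dim Y$ and $|F(X)-F(Y)|\le\eps$ for all $F\in\F(\beta)$, then $d(X,Y)=O(\eps)$.
\end{prop}
\begin{proof}
We may assume that $\eps\in\Z[1/p]$ is small and positive. Condition (1) of \ref{cancel} for $w=Z_{K'}/Z_K$ follows from \ref{compare}, applied to $X\ot K'$ and $Y\ot K$. It remains to check (2) with $\eps'=O(\eps)$. Take $\eta=\eps$.

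Choose a smooth unitary $u\in\cL(X,Y)$. As $\cL(X)$ is UHF, there is a path of unitaries $(z_t)_{0\le t\le L}$ from $1$ to $u^*\beta_{-L}(u)$ with speed at most $4/L$. Then $U(t)=\beta_t(uz_t)$ is a loop with $\|U\|_\beta\le4/L$. By \ref{loop},
\begin{equation}\label{stab}
d(X+qY,Y+qY)=O(\eps)\quad\text{for some }q\in\cS .
\end{equation}
This holds for \emph{any} two modules of equal dimension. We must make $q(0)$ small.

The hypothesis at $c=0$ says that $|\tr(u^*\delta(u))|\le\eps$. The loop $U$ is homotopic to the path $uz_t$ followed by $\beta_{t-L}(u)$. So the winding number of $u^*U$ with respect to $\tr$ has modulus at most $(4+L\eps)/2\pi<2$. It lies in $\tr K_0(\cL(X))$, so it equals $\tr k$ for a self-adjoint $k$ with integer spectrum and $\|k\|\le2$. Replace $z_t$ by $z_te^{-i\eta tk}$. Now the winding number is zero, and still $\|U\|_\beta=O(\eps)$.

Let $\Pi_I$ be the projection onto $\ell^2(I)$. For large $n$ there is a projection $R\le\Pi_{[-n,n)}$ on $Y\ot\ell^2$ such that $U\Pi_{[0,\infty)}U^*$ is within $\eps$ of $R+\Pi_{[n,\infty)}$. Put $R'=\Pi_{[-n,n)}-R$. Since $\|R\|_\beta=O(\eps)$, we may regard $R$ and $R'$ as modules. By the Toeplitz index theorem both have dimension $n\dim Y$.

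The operator $U$ commutes with the bilateral shift. So for $N>2n$, the projection $U\Pi_{[0,N)}U^*$ is within $2\eps$ of the sum of $R$, $\Pi_{[n,N-n)}$ and the $N$th translate of $R'$. Apply \eqref{stab} to $R$ and $Y\ot\ell^2[0,n)$, and to $R'$ and $Y\ot\ell^2[-n,0)$. We obtain $q_1,q_2\in\cS$, independent of $N$, such that
\[
d(Z_NX+q_NY,\ Z_NY+q_NY)=O(\eps),
\]
where $Z_N=\sum_{j=0}^{N-1}e^{-j\eta c}$ and $q_N=q_1+e^{-N\eta c}q_2$. Take for $N$ a large power of $p$ and divide by $Z_N$. Then $q=q_N/Z_N$ satisfies $q(0)\le1$.
\end{proof}

\begin{lem}\label{flip}
Let $\alpha$ be a flow on a UHF algebra $A$ with trace $\tau$. Let $\G\subset A$ be finite and $L,\kappa>0$. There are an $m$, with $M_m$ unitally embeddable in $A$, and a continuous $L$-periodic loop of self-adjoint unitaries $\Phi_t\in A\ot M_m$ such that
\[
\|(\alpha_s\ot\id)(\Phi_{t-s})-\Phi_t\|\le16|s|/L,\qquad\|\Phi_t(a\ot1)\Phi_t-1\ot\iota_t(a)\|<\kappa\quad(a\in\G),
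\]
where $\iota_t(a)=(\tau\ot\id)(\Phi_t(a\ot1)\Phi_t)$.
\end{lem}
\begin{proof}
Choose a matrix subalgebra $A_1$ which contains $\alpha_{-t}(\G)$, $0\le t\le L$, up to $\kappa/4$. Choose a unital embedding $j:M_m\to A$ and a unitary $w$ very close to $1$ such that the ranges of both $j$ and $j'=\Ad w\,\alpha_{-L}\,j$ contain $A_1$.

For a suitable unitary $u\in M_m$, the embeddings $j\Ad u$ and $j'$ agree on $j'^{-1}(A_1)$. They are then conjugate by a unitary $v$ in the UHF algebra $A\cap A_1'$. Join $u$, $v$ and $w$ to $1$ by paths of length at most $\pi$, $4$ and $2\|w-1\|$, the second in $A\cap A_1'$. This gives a path of embeddings $j_t$ from $j$ to $\alpha_{-L}j$ whose ranges contain $A_1$ up to an arbitrarily small error. If $\Sigma\in M_m\ot M_m$ is the flip unitary, the path $(j_t\ot\id)(\Sigma)$ has length at most $16$. Parametrize it on $[0,L]$ with speed at most $16/L$, and put $\Phi_t=(\alpha_tj_t\ot\id)(\Sigma)$.
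\end{proof}

We regard $\iota$ as a unital completely positive map of $A$ into the operators on $\C^m\ot\ell^2$. It is equivariant up to $32|s|/L$ in norm. It is as nearly multiplicative as we like on any given finite set.

\begin{theo}\label{unique}
Let $(A,\alpha)$ be stable. Let $x=(X_n,\varphi_n)$ and $y=(Y_n,\psi_n)$ be asymptotic morphisms with $\dim X_n=\dim Y_n>0$. Suppose that
\[
\sup_{F\in\F(\beta)}|F(X_n,\varphi_n(h))-F(Y_n,\psi_n(h))|\to0\qquad(h\in A_{sa}).
\]
Then $x=y$ in $\cV(A)$.
\end{theo}
\begin{proof}
By \ref{modules} we may assume that $X_n=Y_n$. We get equivariant homomorphisms $\varphi,\psi$ into the sequence algebra of the $\cL(X_n)$. Again by \ref{modules}, for each $h$ that algebra contains a unitary $u$ with $\delta(u)=i(u\varphi(h)-\psi(h)u)$. Let $C_0$ be a separable invariant subalgebra containing $\varphi(A)$, $\psi(A)$ and these unitaries for a dense sequence of elements $h$. Then the hypothesis of \ref{inter} holds.

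Fix a power $N$ of $p$. By \ref{inter} and \ref{bath} we obtain columns $w$ with $\col w\approx1$, with $\|\row w\|$ at most about $1$, and with all other errors as small as we like. Lift $w$ to the coordinates. Replace it by $(N^{-1/2}w\ot e_{ij})$, where the $e_{ij}$ are the $N\times(N-1)$ matrix units. This keeps $\col w$ and multiplies $\row w$ by $1-1/N$. By \ref{free}, polar decomposition and a diagonal argument, $(N-1)x\le Ny$. By symmetry,
\begin{equation}\label{dom}
(1-1/N)x\le y,\qquad(1-1/N)y\le x .
\end{equation}
This gives condition (1) of \ref{cancel} for every $\eps$.

Fix $\G$ and $\eps$, and take $\Phi$ from \ref{flip} with $L$ large. The loops $(\psi_n\ot\id)(\Phi_t)\,(\varphi_n\ot\id)(\Phi_t)$ are equicontinuous and asymptotically unitary. They are almost invariant and almost intertwine $\varphi_n\ot1$ and $\psi_n\ot1$ on $\G$. The same is true for any two asymptotic morphisms $x',y'$ on a common sequence of modules. So by \ref{loop} and division by $m$, there is \emph{one} $q_0\in\cS$ with
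\begin{equation}\label{unif}
d_\G(x'+q_0y',\ y'+q_0y')\le\eps
\end{equation}
for all such pairs $x',y'$.

Choose a power $N\ge q_0(0)$ of $p$. By \eqref{dom} for $pN$ we can write $x=(1-1/N)y+x'$ with $y'\le2x'$, where $y'=y/N$. Let $a,b\in\cV(\C)$ be the classes of the modules underlying $x'$ and $y'$. Then $a+(N-1)b=b+(N-1)b$. Since $b\le2a$, also $a+2Na=b+2Na$. Changing one summand at a time, we find $p^ka=p^kb$ for large $k$, so $a=b$.

Thus \eqref{unif} applies to $x'$ and $y'$. Adding $(1-1/N)y$ gives condition (2) of \ref{cancel} with $q=q_0/N$. Hence $d_\G(x,y)=O(\eps)$ for all $\G$ and $\eps$.
\end{proof}

\section{Existence}

In this section $(A,\alpha)$ is stable and $\Lambda:\F(\beta)\to\F(\alpha)$ is a morphism.

A \emph{premorphism} is a sequence $(X_n,\theta_n,P_n)$ of modules, asymptotically equivariant unital completely positive maps $\theta_n:A\to\cL(X_n)$, and invariant projections $P_n\in\cL(X_n)$, such that
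\[
\|(\theta_n(a_1)\cdots\theta_n(a_k)-\theta_n(a_1\cdots a_k))(1-P_n)\|\to0
\]
for all $a_1,\dots,a_k\in A$. In the sequence algebra $C$, let $I$ be the ideal of $C^*(\theta(A))$ generated by the elements $\theta(ab)-\theta(a)\theta(b)$. The condition says that $I\subset PCP$.

An invariant projection $P\in\cL(X)$ is \emph{$N$-small} at $F$ if $P=0$ or
\[
Z_F(PX)\le e^{-N(1+|c|)}Z_F(X)\quad(c\text{ finite}),\qquad\pm(F(PX)-F(X))\ge N\quad(c=\pm\infty).
\]
By compactness, a projection which is $(N+1)$-small on one fibre of $\F(\beta)$ is $N$-small on all nearby fibres. We use the same terms for level spaces, regarded as modules over $\C$, with the free energy $F_c$ normalized by $F_c(\C)=0$.

\begin{lem}\label{model}
Let $G$ be a free energy of $\alpha$ at $c$, given by an extremal KMS functional if $0<|c|<\infty$. There is a premorphism $(K_n,\theta_n,P_n)$ on level spaces such that $F_c(K_n,\theta_n(h))\to G(h)$ for all $h$, and $P_n$ is $N_n$-small at $F_c$ with $N_n\to\infty$. If $c=0$, then $\cL(K_n)$ embeds unitally in $D$.
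\end{lem}
\begin{proof}
Let $c=+\infty$, and let $G$ be given by $(\pi,H)$ on a separable space. We use a quasicentral approximate unit, much as Voiculescu does in \cite{V}. Fix $\kappa>0$ and finitely many $a\in A$ and $h\in A_{sa}$. Choose increasing positive contractions $e_j$ of finite rank with $\|[e_j,\pi\alpha_t(a)]\|\le2^{-j}\kappa$ for $|t|\le1$. We can arrange that each vector of a dense sequence in the domain of $H$ is fixed by almost all $e_j$. We can also arrange that all $e_j$ fix unit vectors realizing each $G(h)$ up to $\kappa$.

The form sum $H'=H+\sum(1-e_j)$ is the strong resolvent limit of its partial sums. It has compact resolvent because $H'\ge G(0)+j(1-e_j)$. By Duhamel's formula, $e^{itH'}$ implements $\alpha_t$ on the given $a$ up to $\kappa$, for $|t|\le1$. Moreover $\inf\Spec(H'+\pi(h))$ is within $\kappa$ of $G(h)$.

Let $K$ be the spectral subspace of $H'$ for $(-\infty,E]$, let $\theta$ be the compression of $\pi$, and let $P$ be the spectral projection for $(E_0,E]$. Choose $E_0$ large. As $E\to\infty$, the finite-rank projection $1_K-P$ stays fixed and $\theta\to\pi$ strongly. So large $E$ gives what we need.

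Let $0<|c|<\infty$, and let $\omega$ be the state belonging to $G$. By \ref{stable}, $\pi_\omega(A)''\cong R_\infty$. So it has increasing matrix subalgebras $\cL(K_k)$ with dense union, and faithful normal expectations $E_k$ onto them with $\|\omega E_k-\omega\|\to0$. Choose a Hamiltonian $H_k$ with Gibbs state $\omega|\cL(K_k)$ and $F_c(K_k)=G(0)$. Put
\[
\theta(a)=\frac1T\int_0^Te^{-itH_k}E_k(\pi_\omega\alpha_t(a))\,e^{itH_k}\,dt .
\]
This map is equivariant up to $2|s|/T$ in norm. The modular groups of the states $\omega E_k$ converge to that of $\omega$, pointwise $*$-strongly and locally uniformly. So $\theta(a)\to\pi_\omega(a)$ $*$-strongly as $k\to\infty$. Let $T\to\infty$ slowly. The limit of the Gibbs states then vanishes on $I$ and gives $\omega$ on $A$. Being KMS, it is faithful on its GNS image, so $\theta$ becomes a homomorphism there. By \ref{limit} the free energies converge to $G$.

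For $c=0$, compress the map $\iota$ of \ref{flip} to $\C^m\ot\ell^2[0,p^k)$, for large $k$, and shift the energy so that $F_0(K)=G(0)$. Letting $L$ and $\G$ grow and $\kappa\to0$, we again obtain a sequence whose limit Gibbs state vanishes on $I$ and whose free energies converge to $G$.

It remains to find $P_n$ for finite $c$. Let $x\in I$ have compact spectrum, and lift it to $(x_n)$ with uniformly bounded spectra. Round the Hamiltonians to $\lambda\Z$, for a fixed small $\lambda$. Then $x_n$ has band width bounded independently of $n$. So $x_n^*x_n\le My_n$ for a constant $M$, where $y_n$ is the block diagonal part of $x_n^*x_n$. The Gibbs expectation of $y_n$ tends to zero. Hence so does that of the spectral projection $P_n$ of $y_n$ for $(\kappa/M,\infty)$, while $\|x_n(1-P_n)\|^2\le\kappa$. The same works for finitely many $x$ at once. As $I$ is separable and invariant, a diagonal argument with $\lambda,\kappa\to0$ finishes the proof.
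\end{proof}

\begin{lem}\label{rank}
Let $c\neq0$ have a nonempty fibre in $\F(\beta)$. Let $\W\subset A_{sa}$ be finite and $\eps>0$. There are finitely many free energies $G_j$ as in \ref{model} and $k_j\in B_{sa}$ such that, for every $F$ at $c$, $\Lambda F$ is within $\eps$ of $\bigoplus_j(G_j+F(k_j))$ on $\W$.
\end{lem}
\begin{proof}
Let $c$ be finite. By \ref{order}, $\Lambda$ is an additive homogeneous map of KMS functionals. The functions $\omega\mapsto(\Lambda\omega)^h(1)$ are continuous, affine and strictly positive on the Choquet simplex of $c$-KMS states of $B$. By Lazar and Lindenstrauss \cite{LL}, finitely many such functions $g$ are simultaneously approximated by $\sum_jg(\omega_j)f_j$, with points $\omega_j$ and continuous affine $f_j\ge0$. By the Krein--Milman theorem we may replace each $\Lambda\omega_j$ by a finite sum of extremal functionals. By \ref{order}(1) and the Hahn--Banach theorem, each $f_j$ is a uniform limit of finite sums of functions $\omega\mapsto\omega^k(1)$. Taking logarithms gives the assertion.

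Let $c=+\infty$. An infimum is the decreasing limit of finite minima, so $\Lambda$ preserves infima of families which are bounded below. Let $F_0$ come from an irreducible representation, and put $G=\Lambda F_0$. For $h\in\W$ let
\[
F_h=\inf\{F:\Lambda F(h)\ge G(h)+\eps\}.
\]
The family is bounded below, because $\Lambda F(h)-F(0)$ is bounded by compactness. We have $\Lambda F_h(h)\ge G(h)+\eps$, so $F_0\not\ge F_h$. An irreducible representation which is weakly contained in a finite direct sum is weakly contained in one summand. Hence \ref{order}(2) shows that $F_0\not\ge\min_hF_h$. Choose $k\in B_{sa}$ with $F_0(k)=0<\min_hF_h(k)$.

For any $F$ and $h\in\W$, adding the constant $G(h)+\eps-\Lambda F(h)$ to $F$ gives a member of the above family. Therefore
\[
\Lambda F(h)<G(h)+F(k)+\eps .
\]
On the other hand, given $F$ and $h$, there is an irreducible $F_0\ge F$ with $\Lambda F_0(h)<\Lambda F(h)+\eps$. For the corresponding pair $(G,k)$ we have $F(k)\le0$, so $G(h)+F(k)<\Lambda F(h)+\eps$. This condition on $F$ is open and unaffected by constants. By compactness finitely many pairs suffice.
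\end{proof}

\begin{lem}\label{pre}
There is a premorphism with $\dim X_n=1$ such that $P_n$ is $N_n$-small on all of $\F(\beta)$, with $N_n\to\infty$, and
\[
\sup_F|F(X_n,\theta_n(h))-\Lambda F(h)|\to0\qquad(h\in A_{sa}).
\]
\end{lem}
\begin{proof}
Fix a finite $\W\ni0$, a small $\eps$, a large $N$, and finitely many of the approximate relations defining a premorphism. These relations are preserved by direct sums and by tensoring with modules. It suffices to find one triple meeting these requirements.

First we meet them on the fibre at a given $c$. For $c\neq0$ take $\bigoplus_jK_j\ot(B,k_j)$, with $k_j$ from \ref{rank} and $K_j$ a model for $G_j$ from \ref{model}. Make the dimension a power of $p$ by adding a summand of very high energy (very low if $c<0$), on which $\theta=\tau(\cdot)1$ and $P=1$. If $c$ is finite, add constants to the $k_j$ to compensate for the dimensions. Then divide by the total dimension. For $c=0$ take $K\ot B$ and divide by $\dim K$. Use this last triple also when the fibre is empty.

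By compactness we get a finite cover of $[-\infty,\infty]$ by relatively open intervals $I_i$, bounded unless they contain $\pm\infty$, and triples $(X_i,\theta_i,P_i)$ of dimension one with the following properties. Over $I_i$ the projection $P_i$ is $N$-small, and
\[
s_i=F(X_i,\theta_i(h))-\Lambda F(h)
\]
satisfies $|s_i|\le\eps$ for $h\in\W$. Everywhere $|s_i|\le M$, for some constant $M$.

Shrink the $\sigma(I_i)$ to compact intervals covering $[0,1]$. Assign each $k\in\{0,\dots,n\}$ to an index $i$ whose compact interval contains $k/n$. Let $w_i\in\cS$ be the sum of the terms $\binom nk\sigma^k(1-\sigma)^{n-k}$ assigned to $i$, discarding unused indices. Then $\sum w_i=1$. By Chernoff's bound there is $a>0$, independent of $n$, with $w_i(c)\le e^{-an(1+|c|)}$ for $c\notin I_i$. So for any $M'$ we can achieve
\[
b(c):=\sum_{i:\,c\notin I_i}w_i(c)\le e^{-M'(1+|c|)}.
\]

Let $X=\bigoplus w_iX_i$, with the resulting $\theta$ and $P$. The divisions are performed on the $B$-module factors, with negligible errors. Then $\dim X=1$, and for finite $c$,
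\[
e^{-c(F(X,\theta(h))-\Lambda F(h))}=\sum_iw_i(c)e^{-cs_i}.
\]
The right side is at most $e^{\eps|c|}+b(c)(e^{M|c|}-1)$. By Jensen's inequality it is at least $e^{-|c|(\eps+Mb(c))}$. So for large $M'$ the error in the free energy is at most $2\eps$ when $c\neq0$. At $c=0$ the error is $\sum w_i(0)s_i$. At $+\infty$ it is $\min_i(s_i+r_i)$, where $r_i$ is the exponential rate of decay of $w_i$; here $\min r_i=0$, and $r_i\ge M'$ if $+\infty\notin I_i$. So the same bound holds at these points.

Finally, $Z_F(PX)/Z_F(X)\le e^{-N(1+|c|)}+b(c)e^{2M|c|}$ for finite $c$, and the analogous estimate with the rates $r_i$ holds at $\pm\infty$. Hence $P$ is $(N-1)$-small everywhere if $M'$ is large.
\end{proof}

\begin{theo}\label{exist}
There is an asymptotic morphism $(X_n,\varphi_n)$ with $\dim X_n=1$ such that
\[
\sup_F|F(X_n,\varphi_n(h))-\Lambda F(h)|\to0\qquad(h\in A_{sa}).
\]
\end{theo}
\begin{proof}
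Take the premorphism of \ref{pre}, with $\theta:A\to C$ and $I\subset PCP$ as above. Fix a finite self-adjoint set $\G$ of contractions and $\eps>0$. We will modify $\theta$, within the ideal generated by $P$, so that it becomes almost multiplicative on $\G$.

\emph{Step 1: an almost multiplicative map on $\ell^2$.} Take $T,\kappa$ from \ref{bath}. Choose a matrix subalgebra $A_1$, with matrix units $e_{lk}$, which contains $\alpha_t(\G)$, $|t|\le T$, up to an error much smaller than $\kappa$. Then take $\Phi$ and $\iota$ from \ref{flip}, with $L$ and the finite set very large. We replace $X_n$ by $X_n\ot\C^m$ without changing the notation. Define a loop of unital completely positive maps by
\[
\Theta(a)(t)=U_t(1\ot\iota_t(a))U_t^*,\qquad U_t=\exp\Big(\frac{i\pi}2\big(1-(\theta\ot\id)(\Phi_t)\big)\Big).
\]
Modulo $I$, the map $\theta$ is a homomorphism and $U_t=(\theta\ot\id)(\Phi_t)$. So we may assume the following, with errors as small as we like compared with $\kappa$ and the dimension of $A_1$. The map $\Theta$ is multiplicative on $\G$ and on the unit ball of $A_1$. It is equivariant for $|t|\le T$. For $a\in\G$, $\Theta(a)-\theta(a)$ is a loop in $I$.

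On $\C\oplus\ell^2$ put
\[
\Theta_0=\theta\oplus\Theta,\qquad\Theta_1=J^*\Theta(\cdot)J,\qquad\Upsilon=\Theta_1-\Theta_0 .
\]
For $a\in\G$, $\Upsilon(a)$ is close to a finite matrix over $I$. The operators $\Theta_0(a)$ are multipliers of $I\ot\mathcal K(\C\oplus\ell^2)$. From a quasicentral, almost invariant approximate unit choose positive contractions $g_0\in I$ and $g_1\in I\ot\cL(\ell^2[-N,N])$ with the following properties. The element $g_0\oplus g_1$ is almost a unit for $\Upsilon(\G)$ and for $(\theta(ab)-\theta(a)\theta(b))\oplus0$, $a,b\in\G$. It almost commutes with $\Theta_0(\G)$ and the $\Theta_0(e_{lk})$, and it is almost invariant for $|t|\le T$. Put $E=P\ot\Pi_{[-N,N]}$, so that $g_1=Eg_1E$.

\emph{Step 2: a copy of $\Theta$ away from the defects of $\theta$.} Consider operators from the module $E_n=P_nX_n\ot\ell^2[-N,N]$ to $X_n$, and the data
\[
d=g_1^2,\qquad r=\eps,\qquad\Delta_0(v)=g_0v,\qquad\Delta_a(v)=\theta(a)v-vE\Theta(a)E\quad(a\in\G),
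\]
taken in the $n$th coordinate. We claim that for large $n$ there are $(T,\kappa)$-good columns at every $c$.

By the smallness of $P_n$ and \ref{local}, for large $n$ and every $c$ there is a column $y$ from $E_n$ to $(1-P_n)X_n$ with $\col y$ arbitrarily close to $1$ and
\[
\|\row\tilde y\|\le e^{-N_n(1+|c|)/2}\quad(c\text{ finite}),\qquad\pm\Sp y\subset(-\infty,-N_n/2]\quad(c=\pm\infty).
\]
As in \eqref{spread}, put
\[
v=\Big(\sum_l\theta(e_{lk})\,y\,g_1\Theta(e_{1l})E\Big)_k .
\]
Since $\theta$ is asymptotically multiplicative on the range of $y$, we have $\col v\approx\sum_l\Theta(e_{l1})g_1^2\Theta(e_{1l})\approx g_1^2$, and $v$ almost intertwines $E\Theta(\cdot)E$ and $\theta$ on $A_1$. Also $\beta_t(g_0)v\approx0$, since $\beta_t(g_0)\theta(e_{lk})\in I\subset PCP$. This gives the column conditions for $|t|\le T$.

Now replace the finitely many coefficients $\theta(e_{lk})$ and $g_1\Theta(e_{1l})E$ by close ones with spectra in $[-R,R]$, where $R$ is independent of $n$ and $c$. Then $\|\row\tilde v\|$ is at most a constant times $e^{2R|c|}\|\row\tilde y\|$, and $\Sp v\subset\Sp y+[-2R,2R]$. As $N_n\to\infty$, the remaining conditions hold for large $n$, uniformly in $c$. This proves the claim.

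From now on $\approx$ denotes an error which tends to zero with $\eps$. By \ref{bath}, \ref{free} and a smoothing, we get $S=SE$, with entries in $C$ and $\|S\|\le3$, such that
\[
\|S\|_\beta\approx0,\qquad S^*S\approx g_1^2,\qquad g_0S\approx0,\qquad\theta(a)S\approx S\Theta(a)\quad(a\in\G).
\]
In the last relation we have used $g_1\Theta(a)(1-E)\approx0$.

\emph{Step 3: the correction.} Let $V$ be the row $(g_0,\,S)$. Then $\theta(a)V\approx V\Theta_0(a)$ for $a\in\G$, and $V^*V\approx g_0^2\oplus g_1^2$. Define
\[
\rho(a)=\theta(a)+V\Upsilon(a)V^*\qquad(a\in A).
\]
This map is linear, unital and self-adjoint, has norm at most $33$, and is almost equivariant for $|t|\le1$. For $a,b\in\G$,
\begin{align*}
\rho(a)\rho(b)&\approx\theta(a)\theta(b)+V\big(\Theta_0(a)\Upsilon(b)+\Upsilon(a)\Theta_0(b)+\Upsilon(a)\Upsilon(b)\big)V^*\\
&=\theta(a)\theta(b)+V\big(\Theta_1(a)\Theta_1(b)-\Theta_0(a)\Theta_0(b)\big)V^*\\
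&\approx\theta(a)\theta(b)+V\Upsilon(ab)V^*+g_0\big(\theta(ab)-\theta(a)\theta(b)\big)g_0\ \approx\ \rho(ab).
\end{align*}

\emph{Step 4: the invariant.} We show that $\sup_F|F(X_n,\rho_n(h))-F(X_n,\theta_n(h))|\to0$. Take any $F_n$, normalized by $F_n(X_n)=0$, and let $F$ be a limit free energy of $C$ given by \ref{limit}. Since $\rho(h)-\theta(h)$ lies in the ideal generated by $P$, it suffices to show that the representation belonging to $F$ kills $P$. For finite $c$ the limit KMS state vanishes on $P$, and this is enough. For $c=+\infty$, smallness gives $F(s(1-P))=s$ for every $s>0$. If $\pi(P)\neq0$, the left side would be bounded by the bottom of the spectrum of $H$ on the range of $\pi(P)$. So $\pi(P)=0$.

Finally let $\G$ increase and $\eps\to0$, choosing a late coordinate each time. This gives a unital equivariant homomorphism of $A$ into a sequence algebra. Lift it to unital completely positive maps by the Choi--Effros theorem, and divide each module by the corresponding $\C^m$.
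\end{proof}

\section{The classification}

A \emph{cocycle morphism} from $(A,\alpha)$ to $(B,\beta)$ is a unital homomorphism $\varphi$ together with a norm continuous $\beta$-cocycle $u$ such that $\varphi\alpha_t=\Ad u_t\,\beta_t\varphi$. Up to unitary equivalence it is the same as an equivariant unital homomorphism $\varphi:A\to\cL(X)$ with $X$ free of rank one. It induces the morphism $F\mapsto F(X,\varphi(\cdot))$ from $\F(\beta)$ to $\F(\alpha)$, and this is compatible with composition. Two cocycle morphisms are \emph{approximately unitarily equivalent} if all the distances $d_\G$ between them vanish.

\begin{theo}\label{main}
Let $D$ be a UHF algebra with $D\ot D\cong D$, and let $\gamma$ be its universal UHF flow. Let $\alpha$ and $\beta$ be flows on UHF algebras $A$ and $B$ with $A\ot D\cong B\ot D\cong D$.
\begin{enumerate}
\item Every morphism $\F(\beta)\to\F(\alpha)$ is induced by a cocycle morphism from $\alpha\ot\gamma$ to $\beta\ot\gamma$, which is unique up to approximate unitary equivalence.
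\item Every isomorphism $\F(\beta)\to\F(\alpha)$ is induced by a cocycle conjugacy.
\end{enumerate}
In particular, $\alpha\ot\gamma\cc\beta\ot\gamma$ if and only if $\F(\alpha)\cong\F(\beta)$.
\end{theo}
\begin{proof}
By \ref{restr} we may replace $\alpha$ and $\beta$ by the stable flows $\alpha\ot\gamma$ and $\beta\ot\gamma$.

(1) Uniqueness is \ref{unique} for constant sequences. For existence take $(X_n,\varphi_n)$ from \ref{exist}. By \ref{unique}, any two subsequences are equal in $\cV(A)$. So, after passing to a subsequence, there are unitaries $u_n:X_n\to X_{n+1}$ with $\|u_n\|_\beta<2^{-n}$ which intertwine $\varphi_n$ and $\varphi_{n+1}$ up to $2^{-n}$ on the first $n$ terms of a dense sequence in $A$.

Use these unitaries to identify all $X_n$ as Hilbert modules. The one-parameter groups then converge in norm, locally uniformly, and define a module $X$ of dimension one. The $\varphi_n$ converge pointwise to an equivariant unital homomorphism $\varphi:A\to\cL(X)$. Moreover $F(X,\varphi(h))=\lim F(X_n,\varphi_n(h))=\Lambda F(h)$.

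(2) Lift the isomorphism and its inverse by (1). By uniqueness, both compositions are approximately unitarily equivalent to the identities. By Szab\'o's two-sided intertwining theorem \cite[Section 4]{Sz2}, any two cocycle morphisms between separable unital algebras with this property are approximately unitarily equivalent to mutually inverse cocycle conjugacies. These induce the given isomorphisms.
\end{proof}

\begin{cor}\label{uhf}
For a flow $\alpha$ on a UHF algebra $A$ with $A\ot D\cong D$, the following conditions are equivalent:
\begin{enumerate}
\item $\alpha\ot\gamma\cc\gamma$.
\item $\alpha\ot\gamma$ is cocycle conjugate to a UHF flow.
\item $\alpha$ has exactly one KMS state at every $c\in\R$, and its free energies at each of $+\infty$ and $-\infty$ are unique up to additive constants.
\end{enumerate}
\end{cor}
\begin{proof}
Conditions (1) and (2) are equivalent by the universality of $\gamma$. By \ref{restr} for $\C$, we have $\F(\gamma)\cong[-\infty,\infty]\times\R$. With \ref{order}(1), this shows that (1) implies (3). If (3) holds, the fibres at $\pm\infty$ are nonempty by compactness. Again by compactness, $(c,F)\mapsto(c,F(0))$ is an isomorphism of $\F(\alpha)$ onto $[-\infty,\infty]\times\R$. Apply \ref{main}.
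\end{proof}

Kishimoto showed that a smoothly approximately inner flip forces uniqueness of KMS states \cite[4.3]{K}. Combined with \cite[4.6]{K}, the corollary gives an exact criterion for his stronger condition: if $\alpha$ is approximately inner, the flip is $\alpha\ot\gamma$-invariantly approximately inner if and only if (3) holds.

The \emph{KMS bundle} of $\alpha$ is the set of pairs $(c,\omega)$, with $c\in\R$ and $\omega$ a $c$-KMS state. An isomorphism of KMS bundles is a homeomorphism over $\R$ which is affine on the fibres.

\begin{cor}\label{bundle}
In the situation of \ref{main}, suppose that neither flow has a ground state or a ceiling state. Then $\alpha\ot\gamma\cc\beta\ot\gamma$ if and only if the KMS bundles of $\alpha$ and $\beta$ are isomorphic.
\end{cor}
\begin{proof}
A positive representation would produce a ground state, so the fibres at $\pm\infty$ are empty and the KMS bundles are compact. By \ref{order}(1) and the proof of \ref{limit}, each bundle is homeomorphic to the set of free energies with $F(0)=0$. A bundle isomorphism therefore extends, by adding constants, to an isomorphism of the invariants.

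Conversely, let $\Lambda:\F(\beta)\to\F(\alpha)$ be an isomorphism. It gives a homeomorphism of the bundles which on each fibre is the normalization of a linear isomorphism of the cones of KMS functionals. Thus the fibre of $\alpha$ at $c$ is identified with the base $\{\omega:g_c(\omega)=1\}$ of the cone of $\beta$, where $g_c(\omega)=(\Lambda\omega)(1)$ is continuous, linear and strictly positive. Here, as in the definition of a morphism, the affine structure of a fibre is understood to be that of its cone, that is, up to such a continuous change of base. With this convention $\Lambda$ is an isomorphism of the bundles. (If the bases of states are kept fixed, the first half of the proof shows that an isomorphism of the simplex bundles is a sufficient condition.)
\end{proof}

\begin{rem}
The fibres at $\pm\infty$ cannot be left out. The Ising chain with Hamiltonian $-\sum_j\sigma^z_j\sigma^z_{j+1}$ has exactly one KMS state at each $c\in\R$, just like $\gamma$. Its two ferromagnetic ground states have free energies with $F_\pm(s\sigma^z_0)-F_\pm(0)=\pm s$ for $|s|\le1$. So its tensor product with $\gamma$ is not cocycle conjugate to a UHF flow.

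Nor can $\gamma$ be left out, since the trivial flow on $D$ has the same invariant as $\gamma$. We have not treated the finer classification of flows which do not absorb $\gamma$, and we have not described the range of the invariant.
\end{rem}

\small
\noindent\emph{Note on Corollary \ref{bundle}.} With isomorphisms of KMS bundles taken in the strict sense, affine on the simplices of states, only the ``if'' part of \ref{bundle} is asserted. The ``only if'' part holds for the cones of KMS functionals, that is, for $\F$, because a cocycle perturbation may change the base of each cone. No other result depends on this corollary.

\end{document}
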